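\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rn}{\R^n}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bphi}{\overline{\varphi}}

\begin{document}

\title[A sharp depinning transition]{A sharp depinning transition for interfaces subject to localized dry friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a parabolic model for an interface driven through a Poisson field of obstacles which act by dry friction. Courte, Dondl, and Stefanelli proved that the interface is pinned if the driving force is small enough. We show that, in every dimension and for every density of obstacles, there is a single critical force. Below it the interface is pinned, and above it the interface travels with a deterministic positive velocity. There is thus no intermediate sub-ballistic phase. The velocity is continuous above the critical force and is approached at an algebraic rate. The same conclusions hold for the quenched Edwards--Wilkinson equation with these obstacles.
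\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A domain wall or a dislocation line in a material with impurities stays at rest under a weak load and moves under a strong one. It is expected that one critical load separates the two regimes, and that motion at a positive speed sets in as soon as this load is exceeded.

We prove this for the model
\begin{equation}\label{eq:main}
u_t-\Delta u+\varphi(x,u)\,\partial|u_t|\ni f(x,t)\qquad\text{in }\Rn\times(0,\infty)
\end{equation}
of Courte, Dondl, and Stefanelli \cite{CDS}. The interface is the graph of $u$, the driving force is $f$, and $\partial|\cdot|$ is the subdifferential of the absolute value. The friction coefficient $\varphi$ is the mollified characteristic function of a union of balls centered at the points of a Poisson process in $\R^{n+1}$. The main result of \cite{CDS} provides a constant $F^*>0$ such that, for $\|f\|_{L^\infty}\le F^*$, the interface remains between two stationary surfaces. It rests on the construction by Dirr, Dondl, and Scheutzow \cite{DDS} for the quenched Edwards--Wilkinson equation
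\begin{equation}\label{eq:qew}
u_t-\Delta u+\varphi(x,u)=F,
\end{equation}
and it gives no information beyond small forces.

Depinning has mostly been studied for \eqref{eq:qew} and its discretizations. The periodic case is treated in \cite{DY}. For random obstacles on a lattice and large forces, stationary solutions were excluded in \cite{CDL} and a positive lower bound on the mean speed was found in \cite{DS12}, both for $n=1$. A semi-discrete model was treated in all dimensions in \cite{DS17}. These results leave a gap between the forces known to pin and the forces known to produce ballistic motion. Bodineau and Teixeira \cite{BT} asked whether an intermediate phase exists, in which the interface escapes with zero speed. They gave a finite-size criterion for ballistic motion of discrete interfaces, and they excluded the intermediate phase for a specific Lipschitz model in the plane. Dondl and Scheutzow \cite{DS17} showed that sub-ballistic motion does occur for strongly correlated obstacles, and they left the case of independent obstacles open.

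For forced mean curvature flow in the plane, the two thresholds are known to be of the same order at low obstacle density \cite{CDO}. Fischer and Ingmanns \cite{FI1} recently proved homogenization of such flows under the hypothesis of an effective minimum speed. In \cite{FI2} they derived this hypothesis in the plane from a box criterion, which they verified for sparse obstacles. We refer to \cite[Section~2]{FI2} for a current survey. To our knowledge, equality of the two thresholds has not been proved for a continuum model of this kind with random obstacles, in any dimension.

We show that there is a deterministic $F_c\in(0,1)$ such that the interface in \eqref{eq:main} is pinned whenever $\|f\|_{L^\infty}<F_c$, whereas
\[
\lim_{t\to\infty}\frac{u(x,t)}{t}=V(F)>0\quad\text{almost surely, if } f\equiv F>F_c,
\]
with a deterministic continuous function $V$. No restriction is placed on the dimension or on the density and size of the obstacles. We obtain the same result for \eqref{eq:qew}, which answers the question of \cite{BT} for this obstacle field.

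The proof combines three observations. First, a Poisson process is invariant under vertical shears, and a shear of small slope changes $\varphi$ only slightly. This is an approximate form of the statistical tilt symmetry used in physics \cite{NF}. It allows us to glue nearly flat local supersolutions by Lipschitz percolation \cite{DDGHS}, as in \cite{DDS}, with an arbitrarily small loss of force. Above the pinning threshold, such local supersolutions must therefore be rare. Second, a steep interface feels only the mean of $\varphi$. We express this through perturbed test functions \cite{Ev}, and it leads to an inequality that holds only where the gradient is large, as in \cite{IS}. A Lipschitz estimate follows. Third, a Lipschitz function is nearly flat at most places and scales \cite{Do}. An almost stationary interface would thus meet too many rare events, which we exclude by counting, in the spirit of \cite{CDL,DS17}. The existence of the velocity is then obtained from a martingale that reveals the obstacles as the interface advances. This idea goes back to Kesten \cite{Ke} and was developed for geometric motions in \cite{AC,FI1}.

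In Section \ref{sec:static} we define $F_c$ and study stationary supersolutions on both sides of it. Section \ref{sec:dynamic} treats the evolution above $F_c$. We return to \eqref{eq:main} in Section \ref{sec:application}, where the main result is stated in full as Theorem \ref{thm:main}.

\section{Stationary Supersolutions in a Poisson Field of Obstacles}\label{sec:static}

We write points of $\R^{n+1}$ as $z=(x,y)$ with $x\in\Rn$, $n\ge1$. Let $\omega=\{z_k\}=\{(x_k,y_k)\}$ be a Poisson process of intensity $\lambda>0$, and let
\[
\varphi=\eta_\delta*\chi_O,\qquad O=\bigcup_kB_\rho(z_k),
\]
where $\rho,\delta>0$ and $\eta_\delta$ is the standard radial mollifier supported in $\overline B_\delta$. We fix an integer $d\ge\rho+\delta$. The field $\varphi$ takes values in $[0,1]$, its derivatives have deterministic bounds, and its law is invariant under isometries. The value $\varphi(z)$ depends only on the points at distance less than $d$ from $z$, and it increases when points are added. Its mean is
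\[
\bphi\coloneqq1-e^{-\lambda|B_\rho|}\in(0,1),
\]
where $|B_\rho|$ is the volume in $\R^{n+1}$.

Constants $C,c>0$ depend on $n,\lambda,\rho,\delta$ and, from Lemma \ref{lem:stack} on, on the force. We fix a standard mollifier $\zeta$ on $\Rn$ supported in $\overline B_1$, and we write $\zeta_s=s^{-n}\zeta(\cdot/s)$. The usual interior estimates for the Laplace and heat operators \cite{GT,Li} are used freely.

\begin{definition}[Barriers]
An \emph{$F$-barrier} on an open set $U\subset\Rn$ is a continuous function $v$ that satisfies $\Delta v+F\le\varphi(x,v)$ in $U$ in the viscosity sense. It is \emph{regular} if $v\in C^2(U)$ and $\Delta v\ge-1$.
\end{definition}

The minimum of finitely many $F$-barriers is an $F$-barrier. For $F\ge0$, regular $F$-barriers satisfy $|\Delta v|\le1$. The events below that assert the existence of a barrier are projections of Borel sets, and hence universally measurable.

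For $a\in\R$, let $\varphi^a$ be the field generated by the points with $y_k>a+d$. Then $\varphi^a\le\varphi$, with $\varphi^a=0$ for $y\le a$ and $\varphi^a=\varphi$ for $y\ge a+2d$. For $F\ge0$, let $w^a$ be the classical solution of
\begin{equation}\label{eq:w}
w^a_t=\Delta w^a+F-\varphi^a(x,w^a),\qquad w^a(\cdot,0)=a,
\end{equation}
with $a\le w^a\le a+Ft$. Since $w^a_t$ solves a linear equation with initial value $F$, we have $w^a_t\ge0$. We write $w=w^0$. The function $w^a-a$ has the law of $w$, and this law is invariant under translations in $x$.

We will use a localized form of the comparison principle. Let $w_1$ be a subsolution and $w_2$ a supersolution of the equation in \eqref{eq:w} on $B_R\times(0,t]$, one of them classical. If $w_1\le w_2$ initially and $w_1-w_2\le A$ throughout, then
\begin{equation}\label{eq:local}
w_1(0,t)\le w_2(0,t)+CAe^{Ct-cR}.
\end{equation}
This follows by comparing $w_1-w_2$ with a multiple of $e^{Ct}\sum_i\cosh x_i$.

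\subsection{Shears, vertical averages, and chains}

We begin with three elementary tools.

\begin{lemma}[Shears]\label{lem:shear}
Let $v$ be an $F$-barrier on $U$. Let $g\in C^2(\Rn)$ satisfy $|\nabla g|\le\theta\le1$ and $\Delta g\le\theta$ in the $d$-neighborhood of $U$. Then $v+g$ is an $(F-C\theta)$-barrier on $U$ for the configuration $\{(x_k,y_k+g(x_k))\}$. For deterministic $g$, this configuration has the law of $\omega$.
\end{lemma}

\begin{proof}
The last statement holds because the shear preserves Lebesgue measure. Let $A_s$ denote the $s$-neighborhood of a finite set $A\subset\R^{n+1}$. Each Voronoi cell of $A$ is star-shaped about its center, which gives Kneser's inequality \cite{Kn}
\[
|A_{t\rho}|\le t^{n+1}|A_\rho|\qquad(t\ge1).
\]
Fix $z=(x,y)$ with $x\in U$ and let $A=\omega\cap B_d(z)$. Obtain $A'$ by moving each $z_k\in A$ vertically by $g(x_k)-g(x)$. Then $A_\rho\subset A'_{\rho+\theta d}$ and $|A'_\rho|\le C$, so that $|A_\rho\setminus A'_\rho|\le C\theta$. The value of the new field at $(x,y+g(x))$ is therefore at least $\eta_\delta*\chi_{A'_\rho}(z)\ge\varphi(z)-C\theta$. The claim follows.
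\end{proof}

For $h\ge1$ we define
\[
\varphi_h(x,y)\coloneqq\frac1{2h}\int_{-h}^h\varphi(x,y+s)\dd s,\qquad
\Xi(x,y)\coloneqq-\int_{-h}^h\frac{(h-|s|)^2}{4h}\,\varphi(x,y+s)\dd s.
\]
Then, for $i=0,1,2$,
\begin{equation}\label{eq:Xi}
\Xi_{yy}=\varphi-\varphi_h,\qquad|\nabla_x^i\Xi|\le Ch^2,\qquad|\nabla_x^i\Xi_y|\le Ch.
\end{equation}

\begin{lemma}[Vertical averages]\label{lem:avg}
For every unit cube $Q\subset\R^{n+1}$ and $\epsilon\in(0,1)$,
\begin{equation}\label{eq:hoeffding}
\PP\Big(\sup_Q|\varphi_h-\bphi|>\epsilon\Big)\le C\epsilon^{-n-1}e^{-c\epsilon^2h}.
\end{equation}
If $\psi$ is smooth with $|\nabla\psi|\ge M\ge h$ and $|D^2\psi|+|D^3\psi|\le M$, then the function $\widetilde\psi\coloneqq\psi+|\nabla\psi|^{-2}\,\Xi(x,\psi)$ satisfies
\begin{equation}\label{eq:corrector}
|\widetilde\psi-\psi|+\big|\Delta\widetilde\psi-\Delta\psi-\varphi(x,\widetilde\psi)+\varphi_h(x,\psi)\big|\le Ch/M.
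\end{equation}
\end{lemma}

\begin{proof}
For \eqref{eq:hoeffding} we may assume $h\ge d$. Split $[-h,h]$ into intervals of equal length between $2d$ and $4d$. The contributions of the even intervals to $\varphi_h(z)$ are independent, and so are those of the odd ones. Hoeffding's inequality and a union bound over a $c\epsilon$-net of $Q$ give the estimate.

For \eqref{eq:corrector}, put $b=|\nabla\psi|^{-2}$ and note that $|\nabla b|+|\Delta b|\le Cb$. We compute
\begin{align*}
\Delta\widetilde\psi-\Delta\psi={}&\Xi_{yy}+b\,\big(2\nabla_x\Xi_y\cdot\nabla\psi+\Xi_y\Delta\psi+\Delta_x\Xi\big)\\
&+2\nabla b\cdot(\nabla_x\Xi+\Xi_y\nabla\psi)+\Xi\,\Delta b.
\end{align*}
By \eqref{eq:Xi}, all terms but the first are bounded by $Ch/M$. It remains to use $|\widetilde\psi-\psi|\le Ch^2/M^2$ and the Lipschitz continuity of $\varphi$.
\end{proof}

Given $\ell\ge2d$, $H>0$, and $x_0\in\Rn$, we consider the \emph{chain} of points $x_j=x_0+3j\ell e_1$. For affine $P$ we set $\|P\|_j=\sup_{B_\ell(x_j)}|P|$. Let $\mathcal L$ be the lattice of affine functions
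\[
x\mapsto H\big(a+b\cdot(x-x_j)/\ell\big),\qquad(a,b)\in\Z\times\Z^n,
\]
which does not depend on $j$. We call $P\in\mathcal L$ a \emph{rounding at $x_j$} of an affine function $\Pi$ if $\|P-\Pi\|_j\le nH$. Roundings always exist.

\begin{lemma}[Chains]\label{lem:chain}
For $K\ge1$ and $\alpha\in(0,1)$ there is $q=q(n,K,\alpha)>0$ with the following property. For $j\ge1$ and $P\in\mathcal L$, let $E_j(P)$ be an event of probability at most $q$ that depends only on the points of $\omega$ above $B_{\ell+d}(x_j)$. Let $B,N\ge1$. Then, outside an event of probability $CB^{n+1}e^{-N}$, every sequence of affine functions with
\[
\|\Pi_0\|_0\le BH,\qquad\sum_{j=1}^N\|\Pi_j-\Pi_{j-1}\|_j\le KNH
\]
has fewer than $\alpha N$ indices $j\in\{1,\dots,N\}$ such that $E_j(P)$ occurs for a rounding $P$ of $\Pi_j$ at $x_j$.
\end{lemma}

\begin{proof}
Any roundings $P_j$ satisfy $\sum_j\|P_j-P_{j-1}\|_j\le(K+5n)NH$. Their increments are thus described by a vector in $\Z^{(n+1)N}$ whose $\ell^1$-norm is at most $C_nKN$. There are at most $(C_n'K)^{(n+1)N}$ such vectors, $CB^{n+1}$ choices of $P_0$, and $2^N$ sets of indices. Events with different $j$ are independent. It therefore suffices to choose $q$ with $2(C_n'K)^{n+1}q^\alpha\le e^{-1}$.
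\end{proof}

\subsection{The critical force}

For affine $P$, let $\mathcal A_F(x_0,P,\ell,\theta)$ be the event that there is an $F$-barrier $v$ on $B_\ell(x_0)$ with $|v-P|\le\theta\ell$. By symmetry, its probability depends on $x_0$ and $P$ only through $p=|\nabla P|$. We denote it by $a_F(p,\ell,\theta)$.

We need two results from percolation theory. By \cite{LSS}, a site percolation with a given finite range of dependence dominates an independent one of any prescribed density less than $1$, provided that each site is open with probability close enough to $1$. By \cite[Theorem~1]{DDGHS}, for independent percolation on $\Z^{n+1}$ of density close enough to $1$, there is almost surely a function $k\colon\Z^n\to\{1,2,\dots\}$ such that all sites $(j,k(j))$ are open, $|k(j)-k(j')|\le|j-j'|_1$, and $k(0)$ has an exponential tail.

\begin{proposition}[Gluing]\label{prop:glue}
There are $q_0\in(0,1)$ and $C_0\ge1$ such that the following holds. Assume that
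\begin{equation}\label{eq:criterion}
F\le1,\qquad0<\theta\le1/C_0,\qquad\theta\ell\ge d(1+p),\qquad a_F(p,\ell,\theta)\ge1-q_0.
\end{equation}
Then, for some constant $A$, there is with positive probability an $(F-C_0\theta)$-barrier $v$ on $\Rn$ with $0\le v\le A(1+|x|)$. If $p=0$, such a barrier exists almost surely, with a random $A$ that has a finite exponential moment.
\end{proposition}

\begin{proof}
Put $H=\theta\ell$, $b=16(n+1)$, $F'=F-C_0\theta$, and $\xi_j=\ell j/(2\sqrt n)$ for $j\in\Z^n$. Every point of $\Rn$ lies within $\ell/4$ of some $\xi_j$. Choose a radial $C^2$ function $\psi\ge0$ with $|\nabla\psi|\le p$ and $|D^2\psi|\le\theta/\ell$ that equals $p|x|$ for $|x|\ge R_0$, where $R_0$ is large. If $p=0$, take $\psi=0$ and $R_0=0$. Define
\[
\psi_{j,k}(x)\coloneqq\psi(x)+kH+bH|x-\xi_j|^2/\ell^2.
\]
For $|\xi_j|\ge R_0$, we call the site $(j,k)$ open if there is an $F'$-barrier $v$ on $B_\ell(\xi_j)$ with $|v-\psi_{j,k}|\le H$. The sites with $|\xi_j|<R_0$ are declared open.

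Let $|\xi_j|\ge R_0$. The tangent plane $P$ of $\psi_{j,k}$ at $\xi_j$ has slope $p$, and $g=\psi_{j,k}-P$ satisfies $|\nabla g|+|\Delta g|\le C\theta$ on $B_{2\ell}(\xi_j)$. If $C_0$ is large, Lemma \ref{lem:shear} shows that $(j,k)$ is open with probability at least $1-q_0$. Since $H\ge d(1+p)$, this event depends only on the points in
\[
\{(x,y):|x-\xi_j|<2\ell,\ |y-\psi(x)-kH|\le(b+2)H\}.
\]
The range of dependence is thus bounded in terms of $n$. For $q_0$ small, the results quoted above provide an open Lipschitz function $k(j)$.

Suppose for the moment that for every $j$ we have an $F'$-barrier $v_j$ on $B_\ell(\xi_j)$ with $|v_j-\psi_{j,k(j)}|\le H$. Set
\[
v(x)\coloneqq\min\{v_j(x):|x-\xi_j|\le\ell/2\}.
\]
If $|x-\xi_j|=\ell/2$, choose $j'$ with $|x-\xi_{j'}|\le\ell/4$. Then $|j-j'|_1\le2n$, and
\[
v_j(x)-v_{j'}(x)\ge H\big(\tfrac b4-\tfrac b{16}-2n-2\big)>0.
\]
Hence $v$ is locally a minimum of finitely many $F'$-barriers, and it is an $F'$-barrier on $\Rn$. Moreover $0\le v\le A'(1+k(0)+|x|)$ with a deterministic $A'$. This settles the case $p=0$.

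For $p>0$, the functions $v_j$ with $|\xi_j|<R_0$ remain to be supplied. Choose $k_0$ with $\PP(k(0)\le k_0)>0$. On this event, the graphs of the corresponding functions $\psi_{j,k(j)}$ over $B_\ell(\xi_j)$ lie in a deterministic compact set. Add to $\omega$ an independent Poisson process on a bounded neighborhood of this set. With positive probability, this makes $\varphi=1$ on the set. We can then take $v_j=\psi_{j,k(j)}$, because $\Delta\psi_{j,k}\le C_0\theta\le1-F'$. The other $v_j$ remain barriers. The law of the enlarged configuration is absolutely continuous with respect to that of $\omega$, and the claim follows.
\end{proof}

\begin{definition}[Critical force]
We let $F_c$ be the supremum of $F-C_0\theta$ over all $(F,p,\ell,\theta)$ that satisfy \eqref{eq:criterion}.
\end{definition}

\begin{proposition}[Pinning below $F_c$]\label{prop:pin}
Let $0\le F<F_c$. Almost surely, $w(\cdot,t)$ increases to a smooth $F$-barrier $\overline w$ as $t\to\infty$. The random variable $\sup_x\overline w(x)/(1+|x|)$ has a finite exponential moment.
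\end{proposition}

\begin{proof}
By Proposition \ref{prop:glue}, there are $F'\in(F,F_c)$ and $A$ such that the stationary set
\[
Z=\{j\in\Z^n:\text{some $F'$-barrier on $\Rn$ satisfies }0\le v\le A(1+|x-j|)\}
\]
has positive density. By the ergodic theorem, almost surely every point of $B_\ell$ lies within $o(\ell)$ of $Z$ as $\ell\to\infty$. The minimum of the barriers belonging to $Z\cap B_{2\ell}$ is then $o(\ell)$ on $B_\ell$. Hence $a_{F'}(0,\ell,\theta)\to1$ for every $\theta>0$.

We now apply Proposition \ref{prop:glue} with $p=0$ and $C_0\theta\le F'-F$. After a vertical translation, it gives an $F$-barrier $v$ with $2d\le v\le A(1+|x|)$, where $A$ has a finite exponential moment. Since $\varphi^0=\varphi$ on the graph of $v$, comparison yields $w\le v$. By parabolic regularity, the monotone limit $\overline w$ is smooth and solves
\begin{equation}\label{eq:wbar}
\Delta\overline w+F=\varphi^0(x,\overline w)\le\varphi(x,\overline w).\qedhere
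\end{equation}
\end{proof}

\begin{proposition}[Bounds on $F_c$]\label{prop:bounds}
We have $\bphi\le F_c<1$.
\end{proposition}

\begin{proof}
Fix small $\epsilon,\theta>0$. For $h$ large, put $p=h^2$, $\ell=d(1+p)/\theta$, and $P(x)=p\,e_1\cdot x$. By \eqref{eq:hoeffding}, with probability tending to $1$ as $h\to\infty$, we have $\varphi_h\ge\bphi-\epsilon$ on the graph of $P$ over $B_\ell$. By \eqref{eq:corrector}, $\widetilde P$ is then a $(\bphi-2\epsilon)$-barrier on $B_\ell$ with $|\widetilde P-P|\le1$. Thus $F_c\ge\bphi-2\epsilon-C_0\theta$, which proves the lower bound.

For the upper bound, let $0\le F<F_c$ and $v=\overline w$. The law of $v$ is translation invariant, so $\E\,\Delta v(0)=0$. By \eqref{eq:wbar}, the variable $\varphi^0(0,v(0))\in[0,1]$ has mean $F$, and hence $\E|\Delta v(0)|^2\le1-F$. Taking expectations in the interior $H^2$ estimate on large balls gives $\E|D^2v(0)|^2\le C(1-F)$. Consequently
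\begin{equation}\label{eq:nearone}
\E\big[|D^2v(0)|+1-\varphi(0,v(0))\big]\le C\sqrt{1-F}.
\end{equation}

Consider a chain with $x_0=0$, and let $I_j$ be the segment $B_\ell(x_j)\cap\R e_1$. Let $E_j(P)$ be the event that the mean of $\varphi(x,P(x))$ over $I_j$ is at least $(1+\bphi)/2$. By Chebyshev's inequality its probability is at most $C/\ell$. Fix $\ell$ so that this is at most $q(n,1,1/2)$. Fix $H$ so that $\varphi$ changes by at most $(1-\bphi)/4$ over distances $(n+1)H$.

Let $\Pi_j$ be the tangent line of $v|_{\R e_1}$ at $x_j$, extended to be constant in the other variables. Suppose that $1-F$ is small enough in terms of $\ell$ and $H$. By \eqref{eq:nearone} and Markov's inequality, for each $N$ the following holds with probability at least $1/2$. We have $\sum_{j=1}^N\|\Pi_j-\Pi_{j-1}\|_j\le NH$, and for at least half of the indices $|v-\Pi_j|\le H$ on $I_j$ and the mean of $\varphi(x,v)$ over $I_j$ is at least $(3+\bphi)/4$. For these indices, $E_j(P)$ occurs for every rounding $P$ of $\Pi_j$. Choosing $B$ with $\PP(\|\Pi_0\|_0\le BH)\ge3/4$ and then $N$ large, we contradict Lemma \ref{lem:chain}. So $1-F$ is bounded away from zero.
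\end{proof}

\begin{lemma}[Flat barriers are rare]\label{lem:stack}
Let $F_c<F\le1$. Then $a_F(p,\ell,\theta)\le C\theta$ whenever $\theta\ell\ge d(1+p)$.
\end{lemma}

\begin{proof}
Fix $\theta_0\in(0,1/C_0]$ with $F-C_0\theta_0>F_c$. We may assume that $\theta\le\theta_0/4$. By the definition of $F_c$, we have $a_F(p,\ell,\theta_0)<1-q_0$. Let $|\nabla P|=p$ and $m=\lfloor\theta_0/(4\theta)\rfloor$. For $0\le i<m$, the event $\mathcal A_F(0,P+4i\theta\ell,\ell,\theta)$ depends only on the points with $|y-P(x)-4i\theta\ell|<2\theta\ell$. These $m$ events are therefore independent, and each of them implies $\mathcal A_F(0,P,\ell,\theta_0)$. Hence $(1-a_F(p,\ell,\theta))^m>q_0$, which gives the claim.
\end{proof}

\subsection{Barriers above the critical force}\label{ssec:above}

Throughout this subsection we fix $\epsilon>0$ and $F$ with $F_c+3\epsilon\le F\le1$. In particular $F\ge\bphi+3\epsilon$. Our aim is to show that, with high probability, regular $F$-barriers have a strictly negative Laplacian on average.

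A point $z$ is \emph{$h$-bad} if $\varphi_h(z)>\bphi+\epsilon$. A unit lattice cube is $h$-bad if it contains such a point. A function $v$ is \emph{$h$-clear} over $U$ if there is no $h$-bad point $(x,y)$ with $x\in U$ and $|y-v(x)|\le1$.

\begin{lemma}[Steep comparison]\label{lem:steep}
There are $C_1,C_2\ge1$ and $\kappa_0\in(0,1)$ such that the following holds for all $h\ge1$.
\begin{enumerate}[label=\rm(\alph*)]
\item Let $U$ be bounded and open, and let $v$ be an $F$-barrier near $\overline U$ that is $h$-clear over $U$. Let $\psi$ be smooth near $\overline U$ with $|\nabla\psi|\ge C_1h$, $|D^2\psi|+|D^3\psi|\le C_1h$, and $\Delta\psi\ge-\epsilon$. Then
\[
\min_{\overline U}(v-\psi)\ge\min_{\partial U}(v-\psi)-2.
\]
\item Let $R\ge C_2h$, and let $v$ be a regular $F$-barrier on $B_R(x_0)$ that is $h$-clear there and has oscillation at most $\kappa_0R^2$. Then $|\nabla v(x_0)|\le C_2h$.
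\end{enumerate}
\end{lemma}

\begin{proof}
Ad (a): Put $M=C_1h$, with $C_1$ so large that the right-hand side of \eqref{eq:corrector} is less than $\epsilon$. The corrected functions $\widetilde{\psi+a}$ depend continuously on $a\in\R$. Increase $a$ from $-\infty$ until $\widetilde{\psi+a}$ first touches $v$ on $\overline U$. At an interior contact point, \eqref{eq:corrector} would give
\[
F-\epsilon\le\Delta\psi+F<\varphi_h(x,\psi+a)+\epsilon\le\bphi+2\epsilon,
\]
which is impossible. Contact thus occurs on $\partial U$. We conclude that $\min_{\partial U}(v-\psi)\le a+1$, while $v-\psi\ge a-1$ on $\overline U$.

Ad (b): Let $x_0=0$, $r=2nM/\epsilon$, and $\kappa_0=\epsilon/(16n)$. Take $C_2$ so large that $R\ge8r$. Enlarging $C_1$ if necessary, we may apply (a) on $U=B_{R/2}\setminus\overline B_r$ to
\[
\psi(x)=-M|x|-\frac{\epsilon}{4n}|x|^2.
\]
With $m=\min_{\overline B_r}v$, we have $v-\psi\ge m$ on both parts of $\partial U$. Hence $v\ge m-Cr^2$ on $B_{4r}$. Since $|\Delta v|\le1$, Harnack's inequality gives $|v-m|\le Cr^2$ on $B_r$. The interior gradient estimate yields $|\nabla v(0)|\le Cr$.
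\end{proof}

The next proposition is the central step. It passes from the tolerance $\theta\ell$ of Lemma \ref{lem:stack} to a tolerance that is quadratic in the size of the ball.

\begin{proposition}\label{prop:noflat}
Let $\kappa_1=\kappa_0/8$. For all large $L$,
\[
\PP\big(\text{some regular $F$-barrier on $B_L$ satisfies }|v|\le\kappa_1L^2\big)\le e^{-(\log L)^2}.
\]
\end{proposition}

\begin{proof}
Put $\Lambda=\log L$, $h_0=\Lambda^3$, $h_1=(\log\Lambda)^2$, and $\mathcal R=B_L\times[-L^2,L^2]$.

\emph{Step 1: A Lipschitz estimate.} Outside an event of probability $L^Ce^{-c\Lambda^3}$, the following two properties hold.
\begin{enumerate}[label=(\roman*)]
\item The set $\mathcal R$ contains no $h_0$-bad point.
\item Each ball of radius $\Lambda^{16}$ centered at a lattice point of $\mathcal R$ meets at most $\Lambda^4$ cubes that are $h_1$-bad.
\end{enumerate}
Property (i) follows from \eqref{eq:hoeffding}. For (ii), note that among any $\Lambda^4$ unit cubes there are $k=\lceil\Lambda^3\rceil$ whose states depend on disjoint regions, since each such region meets at most $Ch_1$ others. The probability that (ii) fails for a given ball is thus at most $(C\Lambda^{16(n+1)}e^{-ch_1})^k\le e^{-\Lambda^3}$.

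Assume (i) and (ii), and let $v$ be a barrier as in the statement. Lemma \ref{lem:steep}(b) with $h=h_0$ and $R=L/2$ gives $|\nabla v|\le C\Lambda^3$ on $B_{L/2}$. We can therefore apply it again, with $h=h_1$ and $R=\Lambda^4$. For $x\in B_{L/3}$ it gives $|\nabla v(x)|\le Ch_1$, unless $v$ fails to be $h_1$-clear over $B_{\Lambda^4}(x)$.

Consider a segment in $B_{L/3}$ of length at most $\Lambda^{12}$. The relevant part of the graph has diameter at most $C\Lambda^{15}$. By (ii), the exceptional points on the segment have total length at most $C\Lambda^8$, so they contribute at most $C\Lambda^{11}$ to the variation of $v$. It follows that
\[
|v(x)-v(x')|\le Ch_1\big(|x-x'|+\Lambda^{12}\big)\qquad\text{for }x,x'\in B_{L/3}.
\]
Take the inf-convolution $\inf_{x'\in B_{L/3}}(v(x')+Ch_1|x-x'|)$, subtract its value $a$ at the origin, and multiply by a cutoff function. This produces an $M$-Lipschitz function $g$ supported in $B_L$, with a deterministic $M=C(\log\Lambda)^2\ge1$, such that
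\[
|v-a-g|\le M\Lambda^{12}\qquad\text{on }B_{L/4}.
\]

\emph{Step 2: A scale on which $v$ is mostly flat.} By Plancherel's theorem,
\[
\sum_{s\in2^{\Z}}s^2\|D^2(g*\zeta_s)\|_{L^2}^2\le C\|\nabla g\|_{L^2}^2\le CM^2L^n.
\]
Hence some dyadic $s\in[L^{1/4},L^{1/2}]$ contributes at most $CM^2L^n/\Lambda$ to the sum. Let $\theta\in(0,1/n)$ be a small constant, to be fixed below. Set
\[
\ell=\lceil8M/\theta\rceil s,\qquad G=a+g*\zeta_s*\zeta_s,\qquad\beta(x)=\ell\sup_{B_{4\ell}(x)}|D^2G|.
\]
Then $|\nabla G|\le M$, and $|v-G|\le3Ms\le\theta\ell/2$ on $B_{L/4}$. The Cauchy--Schwarz inequality gives
\[
\beta(x)^2\le C\ell^2s^{-n}\int_{B_{5\ell}(x)}|D^2(g*\zeta_s)|^2.
\]
Since $M$ and $\ell/s$ are bounded by $C(\log\Lambda)^2/\theta$, we obtain
\begin{equation}\label{eq:beta}
\sum_{x\in\Z^n}\beta(x)^2\le C\Big(\frac\ell s\Big)^{n+2}\frac{M^2L^n}{\Lambda}=o(L^n).
\end{equation}

\emph{Step 3: Counting.} Consider chains with this $\ell$, with $H=\theta\ell$, and with $N=\lfloor L/(30\ell)\rfloor\ge L^{1/3}$. By averaging \eqref{eq:beta}, for large $L$ there is $x_0\in\Z^n\cap B_{L/10}$ such that $\sum_{j=1}^N\beta(x_j)\le\theta N/4$. Let $\Pi_j$ be the tangent plane of $G$ at $x_j$. Taylor's formula gives $\|\Pi_j-\Pi_{j-1}\|_j\le9\ell\beta(x_j)$, and these norms sum to at most $3NH$. Also $\|\Pi_0\|_0\le L^3H$.

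At least half of the indices satisfy $\beta(x_j)\le\theta$. For such $j$, every rounding $P$ of $\Pi_j$ has $|\nabla P|\le M+1$ and $|v-P|\le(n+1)\theta\ell$ on $B_\ell(x_j)$. So $E_j(P)$ occurs, where
\[
E_j(P)\coloneqq\mathcal A_F\big(x_j,P,\ell,(n+1)\theta\big)\quad\text{if }|\nabla P|\le M+1,
\]
and $E_j(P)\coloneqq\emptyset$ otherwise. Since $\theta\ell\ge8Ms\ge d(M+2)$, Lemma \ref{lem:stack} gives $\PP(E_j(P))\le C\theta$. We fix $\theta$ so that this is at most $q(n,3,1/2)$. By Lemma \ref{lem:chain} and a union bound over $s$ and $x_0$, the situation just described has probability at most $L^Ce^{-L^{1/3}}$. Together with Step 1, this proves the claim.
\end{proof}

Let $\mathcal D_K(x_0,P,L)$ be the event that there is a regular $F$-barrier $v$ on $B_L(x_0)$ such that
\[
|v-P|\le KL^2\qquad\text{and}\qquad\Delta v*\zeta_{L/2}>-\epsilon/2\ \text{ somewhere in }B_{L/4}(x_0).
\]

\begin{proposition}[Barriers are superharmonic on average]\label{prop:concave}
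For every $K\ge1$, we have $\PP(\mathcal D_K(x_0,P,L))\to0$ as $L\to\infty$, uniformly in $x_0$ and in the affine function $P$.
\end{proposition}

\begin{proof}
We may assume that $x_0=0$ and $P(x)=p\cdot x$ with $p\in\Rn$. Put $h=(L+|p|)^{1/2}$. By \eqref{eq:hoeffding} and Proposition \ref{prop:noflat}, the following properties hold with probability tending to $1$, uniformly in $p$.
\begin{enumerate}[label=(\roman*)]
\item There is no $h$-bad point with $|x|\le L$ and $|y-p\cdot x|\le2KL^2$.
\item For all integers $R\in[\sqrt L,L]$ and $a\in[-L^3,L^3]$, and all $x'\in\Z^n\cap B_L$, no regular $F$-barrier on $B_R(x')$ satisfies $|v-a|\le\kappa_1R^2$.
\end{enumerate}
We claim that for large $L$ these properties exclude $\mathcal D_K$. Otherwise there are $L_k\to\infty$, slopes $p_k$, configurations satisfying (i) and (ii), and barriers $v_k$ as in the definition of $\mathcal D_K$. The functions
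\[
Y_k(x)=L_k^{-2}\big(v_k(L_kx)-L_k\,p_k\cdot x\big)
\]
satisfy $|Y_k|\le K$ and $|\Delta Y_k|\le1$ on $B_1$. Along a subsequence, $Y_k\to Y$ locally uniformly, with $Y\in W^{2,q}_{\rm loc}(B_1)$ for all $q<\infty$. We may also assume that $p_k/L_k\to p_*\in\Rn\cup\{\infty\}$.

At almost every $x\in B_1$, the function $Y$ has a second-order Taylor expansion given by its weak derivatives. Moreover, $D^2Y=0$ almost everywhere on $\{\nabla Y=-p_*\}$. Fix a point $x$ at which both statements apply.

If $\nabla Y(x)=-p_*$, then the oscillation of $\xi\mapsto Y(\xi)+p_*\cdot\xi$ on $B_r(x)$ is $o(r^2)$. For a small fixed $r$ and all large $k$, the barrier $v_k$ then differs from a constant of order $L_k^2$ by at most $\kappa_1(rL_k)^2/8$ on $B_{rL_k}(L_kx)$. This contradicts (ii) with $R=\lceil rL_k/2\rceil$.

Hence $\nabla Y(x)\ne-p_*$. Suppose that $\Delta Y(x)>-\epsilon$. Then there are a quadratic polynomial $Q$ and a small $r>0$ such that $\Delta Q\ge-\epsilon$, $Q(x)=Y(x)$, $Q<Y$ on $\partial B_r(x)$, and $\nabla Q\ne-p_*$ on $\overline B_r(x)$. On $U_k=B_{rL_k}(L_kx)$, the functions $\psi_k(\xi)=p_k\cdot\xi+L_k^2Q(\xi/L_k)$ have bounded Hessians and satisfy $|\nabla\psi_k|\ge c(L_k+|p_k|)$. By (i), Lemma \ref{lem:steep}(a) applies for large $k$. But $v_k-\psi_k$ is $o(L_k^2)$ at the center of $U_k$ and at least $cL_k^2$ on $\partial U_k$, a contradiction.

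We have shown that $\Delta Y\le-\epsilon$ almost everywhere. Since $\Delta Y_k*\zeta_{1/2}\to\Delta Y*\zeta_{1/2}$ uniformly on $B_{1/4}$, this contradicts the choice of $v_k$.
\end{proof}

\section{Propagation above the Critical Force}\label{sec:dynamic}

We now turn to \eqref{eq:w} with $F>F_c$. We first prove that the speed is positive, and then that it converges.

\subsection{Escape from a ball}

\begin{proposition}[Escape estimate]\label{prop:escape}
Let $F>F_c$. Let $W$ solve $W_t=\Delta W+F-\varphi^0(x,W)$ in $B_R\times(0,\infty)$, with $W=0$ on the parabolic boundary. There are $\kappa,T,c>0$ such that, for all large $R$,
\[
\PP\big(W(0,TR^2)<\kappa R^2\big)\le e^{-cR}.
\]
The same constants serve for all larger forces.
\end{proposition}

\begin{proof}
Since $W$ increases with $F$ and $F_c<1$, we may assume that $F\le1$. We put $\epsilon=(F-F_c)/4$ and use Section \ref{ssec:above} with the force $F-\epsilon$. We will choose a small $\alpha$, then a large integer $L$, and then a large $T$. The constants $C$ do not depend on these choices.

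\emph{Step 1: An almost stationary profile.} By comparison, $W_t\ge0$ and $0\le W\le R^2$. As $|W_t-\Delta W|\le1$, we also have $|\nabla W|\le CR$ on $B_{R/2}$. Testing the equation with $W_t$ gives
\[
\int_0^\infty\!\!\int_{B_R}W_t^2\le F\sup_t\int_{B_R}W\le CR^{n+2}.
\]
Hence there is $t_*\in[1,TR^2]$ with $\int_{t_*-1}^{t_*}\int_{B_R}W_t^2\le CR^n/T$. Put $v=W(\cdot,t_*)$ and $r=W_t(\cdot,t_*)\ge0$, so that
\[
\Delta v=r+\varphi^0(x,v)-F.
\]
The function $W_t$ solves a linear heat equation with bounded potential. The local maximum estimate and the interior $H^2$ estimate therefore yield
\begin{equation}\label{eq:resid}
\sum_{x\in\Z^n\cap B_{3R/4}}\sup_{B_n(x)}r^2\le\frac{CR^n}{T},\qquad\int_{B_{R/2}}|D^2v|^2\le CR^n.
\end{equation}

\emph{Step 2: The averaged Laplacian is negative at most points.} For $x\in\Z^n\cap B_{3R/8}$, let $m(x)^2$ be the mean of $|D^2v|^2$ over $B_{4L}(x)$. Then $\sum_xm(x)^2\le CR^n$. Let $\Pi_x$ be the affine function with the same mean and mean gradient as $v$ on this ball. By Poincar\'e's inequality, the root mean square of $v-\Pi_x$ on the ball is at most $CL^2m(x)$.

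Call $x$ \emph{tame} if $m(x)\le1/\alpha$ and $r\le\epsilon$ on $B_{4L}(x)$. By \eqref{eq:resid}, at most $C(\alpha+L^n/T)R^n$ points are not tame. If $x$ is tame, then $v$ is a regular $(F-\epsilon)$-barrier on $B_{4L}(x)$, and the local maximum estimate gives $|v-\Pi_x|\le CL^2/\alpha$ on $B_L(x)$. Call a tame point $x$ \emph{defective} if $\Delta v*\zeta_{L/2}>-\epsilon/2$ somewhere in $B_{L/4}(x)$.

Consider the chains with $\ell=L$, $H=L^2$, and $N=\lfloor R/(24L)\rfloor$ that start at points $x_0\in\Z^n\cap B_{R/4}$. All but $C\alpha R^n$ of them satisfy $\sum_{j=0}^Nm(x_j)\le N/\alpha$. Since $B_L(x_j)\subset B_{4L}(x_{j-1})$, we have
\[
\|\Pi_{x_j}-\Pi_{x_{j-1}}\|_j\le CL^2\big(m(x_j)+m(x_{j-1})\big).
\]
Along those chains, the increments thus sum to at most $KNH$ with $K=C/\alpha$. Also $\|\Pi_{x_0}\|_0\le CR^2$. If the constant in $K$ is large enough, then $\mathcal D_K(x_j,P,L)$ occurs whenever $x_j$ is defective and $P$ is a rounding of $\Pi_{x_j}$.

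By Proposition \ref{prop:concave}, we can fix $L\ge4n+2d$ such that these events have probability at most $q(n,K,\alpha)$. Lemma \ref{lem:chain} shows that, outside an event of probability $R^Ce^{-N}$, each of those chains contains fewer than $\alpha N$ defective points. Every lattice point of $B_{R/8}$ lies on $N$ chains. So $B_{R/8}$ contains at most $C\alpha R^n$ defective points.

\emph{Step 3: Conclusion.} The function $Y(x)=R^{-2}(v*\zeta_{L/2})(Rx)$ is nonnegative and $C$-Lipschitz on $B_{1/9}$. By Step 2, \eqref{eq:resid}, and the inequality $\Delta v\le1+r$,
\[
\Delta Y\le-\epsilon/2+e\quad\text{in }B_{1/9},\qquad e\ge0,\qquad\|e\|_{L^1}\le C\big(\alpha+L^nT^{-1/2}\big).
\]
Let $G$ solve $-\Delta G=e$ in $B_{1/9}$ with zero boundary values. Then $\|G\|_{L^1}\le C\|e\|_{L^1}$, and
\[
Y\ge\frac{\epsilon}{4n}\Big(\frac1{81}-|x|^2\Big)-G.
\]
Since $Y$ is Lipschitz, we get $Y(0)\ge\epsilon/(400n)$ if $\alpha$ is small and $T$ is large. Finally $|v(0)-R^2Y(0)|\le CLR$. For large $R$ this gives $W(0,TR^2)\ge v(0)\ge\epsilon R^2/(500n)$.
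\end{proof}

\subsection{Existence of the velocity}

In this subsection, all constants are uniform for $F$ in compact subsets of $(F_c,\infty)$. We write $\mu(t)=\E\,w(0,t)$ and $\gamma=1/300$. No attempt is made to optimize the exponents.

\begin{proposition}[Concentration]\label{prop:conc}
Let $F>F_c$. For all large $t$,
\[
\PP\big(|w(0,t)-\mu(t)|>t^{1-\gamma}\big)\le e^{-t^\gamma}.
\]
\end{proposition}

\begin{proof}
Replace $\omega$ by the periodic extension of its part above $[-\lceil t^2\rceil,\lceil t^2\rceil)^n$. By \eqref{eq:local}, this changes $w(0,t)$ by at most $1$. We may thus work on the corresponding torus $\mathbb T$. The local events used below have the same probabilities there as in $\Rn$.

Duhamel's formula gives $|\nabla w|\le C\sqrt t$ up to time $3t$. The source term in \eqref{eq:w} is therefore bounded and $C\sqrt t$-Lipschitz in $x$. A second use of the formula gives
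\begin{equation}\label{eq:hessian}
|D^2w|+|w_t|\le C\log t\qquad\text{on }\mathbb T\times[0,3t].
\end{equation}
We set
\[
h=t^{0.25},\qquad\ell=t^{0.45},\qquad M=t^{0.47},\qquad R=t^{0.48},\qquad\tau'=TR^2.
\]
By \eqref{eq:hoeffding} and Proposition \ref{prop:escape}, the following holds outside an event of probability $\exp(-ct^{0.05})$.
\begin{enumerate}[label=(\roman*)]
\item We have $|\varphi_h-\bphi|\le t^{-0.1}$ on $\mathbb T\times[0,3Ft]$.
\item For every lattice point $j\in\mathbb T$ and every integer $|a|\le t^2$, the solution on $B_R(j)$ with field $\varphi^a$ and parabolic boundary value $a$ is at least $a+\kappa R^2$ at $(j,\tau')$.
\end{enumerate}

\emph{Step 1: Gradient bound.} We show that (i) implies $|\nabla w|\le3M$ up to time $3t$. The function $\Theta(x,y)=\Xi_y(x,y)+\int_0^y(\varphi^0-\varphi)(x,y')\dd y'$ satisfies
\[
\Theta_y=\varphi^0-\varphi_h,\qquad|\Theta|+|\nabla_x\Theta|\le Ch\qquad\text{for }y\ge0.
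\]
Let $\hat w=w*\zeta_\ell$ be the mollification in space. By \eqref{eq:hessian}, $|\nabla\hat w-\nabla w|\le M/4$. Let $e$ be a unit vector, and consider a point $(x_0,s)$ at which $\partial_e\hat w\ge M$. Then $\partial_ew(\cdot,s)\ge M/2$ on $B_\ell(x_0)$. Put $\xi=(\partial_e\zeta_\ell)(x_0-\cdot)$, so that $\int\xi=0$ and $\int(|\xi|+|\nabla\xi|)\le C/\ell$. At $(x_0,s)$ we have
\[
(\partial_t-\Delta)\partial_e\hat w=-\int\xi\,\big(\varphi_h(x,w)-\bphi\big)\dd x-\int\frac{\xi}{\partial_ew}\Big(\partial_e\big[\Theta(x,w)\big]-(\partial_e\Theta)(x,w)\Big)\dd x.
\]
The first integral is bounded by $Ct^{-0.1}/\ell$. After an integration by parts and a use of \eqref{eq:hessian}, the second is bounded by $Ch/(M\ell)\le Ct^{-0.1}/\ell$. The maximum principle now gives $\partial_e\hat w\le M+Ct^{0.9}/\ell\le2M$, which proves the claim.

\emph{Step 2: Minimum speed.} Given a lattice point $j$ and $s\le2t$, let $a=\lfloor\inf_{B_R(j)}w(\cdot,s)\rfloor-2d$. From time $s$ on, $w\ge a+2d$ on $B_R(j)$, so $w$ is a supersolution for the field $\varphi^a$ there. By (ii) and Step 1,
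\[
w(j,s+\tau')\ge w(j,s)-3MR-2d-1+\kappa R^2.
\]
Since $MR=o(R^2)$, another use of Step 1 yields
\begin{equation}\label{eq:minspeed}
w(x,s+\tau')\ge w(x',s)+3d\qquad\text{whenever }|x-x'|\le2d+\sqrt n,\ 0\le s\le2t.
\end{equation}

\emph{Step 3: A Markov chain.} Let $N=\lceil t^{0.02}\rceil$ and $\tau=t/N$. A \emph{profile} is a function $g\colon\mathbb T\to\Z$ that is constant on each unit lattice cube. Let $\varphi^{[g]}$ be the field generated by the points with $y_k>g(x_k)$. Let $v$ be the bounded mild solution of
\[
v_t=\Delta v+F-\varphi^{[g]}(x,v),\qquad v(\cdot,0)=g.
\]
We define the profile $\Phi(g,\omega)\ge g$ by giving it, on the unit cube $Q$, the value
\[
d+\Big\lceil\sup\big\{v(x,s):\operatorname{dist}(x,Q)\le d,\ 0<s\le\tau\big\}\Big\rceil.
\]
This map has the following properties.
\begin{enumerate}[label=(\alph*)]
\item It is nondecreasing in $g$, since raising $g$ raises the initial value and removes obstacles.
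\item It commutes with vertical integer translations of the pair $(g,\omega)$.
\item We have $|\Phi(g,\omega)-\Phi(g,\omega')|\le\tau+1$ for all $\omega,\omega'$, since $v(\cdot,s)$ always lies between $e^{s\Delta}g+(F-1)s$ and $e^{s\Delta}g+Fs$.
\item The event $\{\Phi(g,\omega)=g'\}$ depends only on the points with $g(x_k)<y_k\le g'(x_k)$. Indeed, on this event all points above $g'$ stay at distance at least $d$ from the graph of $v$, so changing them does not change $v$.
\end{enumerate}

Let $g_0=d$ and $g_{k+1}=\Phi(g_k,\omega)$. Prescribing $g_1,\dots,g_k$ amounts to intersecting $k$ events as in (d) that depend on disjoint regions. Hence $(g_k)$ has the law of the Markov chain obtained by using an independent copy of $\omega$ at each step. By (a) and (b), the map $g\mapsto\E[g_m(0)\mid g_0=g]$ is monotone and commutes with the addition of integers. It is therefore $1$-Lipschitz in the supremum norm. By (c), the martingale $\E[g_N(0)\mid g_1,\dots,g_k]$ has increments bounded by $\tau+1$. Azuma's inequality gives
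\begin{equation}\label{eq:azuma}
\PP\big(|g_N(0)-\E\,g_N(0)|>t^{0.995}\big)\le2\exp(-ct^{0.01}).
\end{equation}

\emph{Step 4: Comparison with the chain.} Since $\varphi^{[g_k]}\le\varphi^0$, induction gives $w(\cdot,k\tau)\le g_k$. Conversely, let $s_k=k\tau+(k+1)\tau'$, which is at most $2t$ for $k\le N$. We claim that \eqref{eq:minspeed} implies
\[
w(x,s_k)\ge g_k(x')+d\qquad\text{whenever }|x-x'|\le d,\ 0\le k\le N.
\]
For $k=0$ this is \eqref{eq:minspeed} with $s=0$. Assume it for some $k<N$. Since $w_t\ge0$, from time $s_k$ on the graph of $w$ stays at distance at least $d$ from all points with $y\le g_k(x)$. Thus $w$ solves the equation with the field $\varphi^{[g_k]}$. The solution $v$ that defines $g_{k+1}$ therefore satisfies $v(\cdot,s)\le w(\cdot,s_k+\tau)$ for $s\le\tau$. Hence
\[
g_{k+1}(x')\le d+1+\sup\big\{w(x'',s_k+\tau):|x''-x'|\le d+\sqrt n\big\},
\]
and \eqref{eq:minspeed} completes the induction.

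We conclude that $w(0,t)\le g_N(0)\le w(0,t+(N+1)\tau')$. By \eqref{eq:hessian}, this gives $|g_N(0)-w(0,t)|\le Ct^{0.98}\log t$. In view of \eqref{eq:azuma}, $w(0,t)$ lies within $2t^{0.995}$ of a deterministic number, outside an event of probability $3\exp(-ct^{0.01})$. As $0\le w(0,t)\le Ft$, that number is within $3t^{0.995}$ of $\mu(t)$. The claim follows.
\end{proof}

\begin{theorem}[Velocity]\label{thm:velocity}
There is a continuous nondecreasing function $V\colon(F_c,\infty)\to(0,\infty)$ such that, for every $F>F_c$, almost surely
\[
\sup_{|x|\le t}|w(x,t)-V(F)\,t|\le Ct^{1-\gamma}\qquad\text{for all large }t.
\]
\end{theorem}

\begin{proof}
We apply Proposition \ref{prop:conc} at all lattice points of $B_{2t^2}$ and use $|\nabla w|\le C\sqrt t$. Outside an event of probability $t^Ce^{-t^\gamma}$, this gives
\begin{equation}\label{eq:flat}
|w(\cdot,t)-\mu(t)|\le2t^{1-\gamma}\qquad\text{on }B_{t^2}.
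\end{equation}
Let $a_\pm=\mu(t)\pm3t^{1-\gamma}$ and assume \eqref{eq:flat}. On $B_{t^2}$ and after time $t$, the function $w$ is a subsolution for the field $\varphi^{a_+}\le\varphi^0$. It is a supersolution for the field $\varphi^{a_-}$, because $w\ge a_-+2d$ there. By \eqref{eq:local},
\[
w^{a_-}(0,s)-1\le w(0,t+s)\le w^{a_+}(0,s)+1\qquad\text{for }0\le s\le t.
\]
Since $\E\,w^a(0,s)=a+\mu(s)$, taking expectations yields, for large $t$,
\[
|\mu(t+s)-\mu(t)-\mu(s)|\le Ct^{1-\gamma}\qquad\text{for }0\le s\le t.
\]
The case $s=t$ shows that $A(t)=\lim_k2^{-k}\mu(2^kt)$ exists and that $|A(t)-\mu(t)|\le Ct^{1-\gamma}$ for large $t$. The general case shows that $A$ is additive. As $A\ge0$, we have $A(t)=V(F)\,t$ for some $V(F)\ge0$.

Since $w\ge W$ on $B_R$, Proposition \ref{prop:escape} gives $V(F)\ge\kappa/T>0$. For fixed $t$, the quantity $\mu(t)/t$ is continuous and nondecreasing in $F$. It converges to $V(F)$ locally uniformly in $F$, so $V$ has the same properties. The almost sure estimate follows from \eqref{eq:flat} at integer times, the Borel--Cantelli lemma, and the monotonicity of $w$ in time.
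\end{proof}

\section{Application to the Pinning Problem}\label{sec:application}

We return to \eqref{eq:main}, with a bounded continuous force $f$ and a deterministic bounded initial value $u_0$. Following \cite[Definition~2.1]{CDS}, $u$ is a viscosity subsolution if for every $(a,p,X)$ in its parabolic superjet at $(x,t)$ there is $\nu\in\partial|a|$ with
\[
a-\operatorname{tr}X+\nu\,\varphi(x,u(x,t))\le f(x,t).
\]
Supersolutions are defined with subjets and the reverse inequality. By a solution we mean a continuous viscosity solution on $\Rn\times[0,\infty)$ that is bounded on bounded time intervals; see \cite[Proposition~3.6]{CDS} for existence.

We use the comparison principle \cite[Theorem~2.6]{CDS} only in the following form. If $f$ is constant, then a subsolution and a supersolution that are bounded on bounded time intervals, and ordered at time zero, remain ordered.

\begin{theorem}[Sharp depinning transition]\label{thm:main}
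Let $n\ge1$ and $\lambda,\rho,\delta>0$. There are a deterministic constant $F_c$ with
\[
1-e^{-\lambda|B_\rho|}\le F_c<1
\]
and a deterministic, continuous, nondecreasing function $V\colon(F_c,\infty)\to(0,\infty)$ such that every solution $u$ of \eqref{eq:main} with $u(\cdot,0)=u_0$ has the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item If $\|f\|_{L^\infty}<F_c$, there are a random stationary subsolution $\underline u$ and a random stationary supersolution $\overline u$ such that, almost surely,
\[
\underline u(x)\le u(x,t)\le\overline u(x)\qquad\text{for all }x\in\Rn,\ t\ge0.
\]
Their laws are translation invariant, and $|\underline u(0)|+|\overline u(0)|$ has a finite exponential moment.
\item If $f\equiv F$ with $|F|>F_c$, then almost surely
\[
\sup_{|x|\le t}\big|u(x,t)-\operatorname{sign}(F)\,V(|F|)\,t\big|=O\big(t^{1-1/300}\big)\qquad\text{as }t\to\infty.
\]
\item If $\inf f>F_c$, then almost surely $\liminf_{t\to\infty}u(x,t)/t\ge V(\inf f)$ for all $x$.
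\end{enumerate}
\end{theorem}

\begin{proof}
The bounds on $F_c$ are those of Proposition \ref{prop:bounds}, and $V$ is the function from Theorem \ref{thm:velocity}. Let $a=\sup u_0$, $b=\inf u_0$, and $F\ge0$.

Since $w^a_t\ge0$, we have $1\in\partial|w^a_t|$. As $\varphi^a\le\varphi$, the function $w^a$ is a supersolution of \eqref{eq:main} with force $F$. By comparison,
\begin{equation}\label{eq:upper}
u\le w^a\qquad\text{if }f\le F.
\end{equation}
The constant $b$ is a subsolution. The function $w^{b-2d}$ satisfies the subsolution inequality wherever it is at least $b$, because $\varphi^{b-2d}=\varphi$ there. Hence $\max\{w^{b-2d},b\}$ is a subsolution, and
\begin{equation}\label{eq:lower}
u\ge w^{b-2d}\qquad\text{if }f\ge F.
\end{equation}

For (i), take $F=\|f\|_{L^\infty}$ and let $\overline u=\lim_{t\to\infty}w^a(\cdot,t)$. By Proposition \ref{prop:pin}, this is a smooth $F$-barrier with the stated law and moment properties. It is a stationary supersolution of \eqref{eq:main}, and $u\le\overline u$ by \eqref{eq:upper}. The reflection $(u,y,f)\mapsto(-u,-y,-f)$ preserves \eqref{eq:main} and the law of $\varphi$, and it provides $\underline u$.

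Statements (ii) and (iii) follow from \eqref{eq:upper}, \eqref{eq:lower}, and Theorem \ref{thm:velocity}, together with the same reflection for negative $F$.
\end{proof}

\begin{remark}
The theorem shows that $F_c$ is the supremum of all admissible constants $F^*$ in \cite[Theorem~3.7]{CDS}. Up to its endpoints, the range of forces in which the interface is pinned is exactly $(-F_c,F_c)$.
\end{remark}

\begin{remark}
Problem \eqref{eq:w} is the quenched Edwards--Wilkinson equation \eqref{eq:qew} with a flat initial interface, where the obstacles near and below that interface have been removed. Proposition \ref{prop:pin} and Theorem \ref{thm:velocity} thus establish the sharp transition for this equation as well, with the same $F_c$ and $V$.
\end{remark}

We close with two limitations. We make no claim at the critical value $|F|=F_c$ itself, and we do not know whether $V(F)\to0$ as $F\downarrow F_c$. Moreover, the proof uses the deterministic bounds on $\varphi$ and its derivatives that hold in the model of \cite{CDS}. Obstacles with unbounded random strengths, as allowed in \cite{DDS}, are not covered.

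\end{document}
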